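\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{teor}{Theorem}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lem}[teor]{Lemma}
\newtheorem{cor}[teor]{Corollary}
\newtheorem{rem}[teor]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\s}{\sigma}
\newcommand{\be}{\beta}
\newcommand{\La}{\Lambda}
\newcommand{\defi}{\stackrel{\text{def}}{=}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{On the Gibbs states of the Edwards--Anderson model.\\ Uniqueness of the covariant state.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Gaussian Edwards--Anderson spin glass has exactly one translation covariant Gibbs state, in every dimension and at every temperature, zero included. In particular, the ground state metastate is unique and is reached without passing to subsequences. Moreover, for almost all couplings, all Gibbs states at a given temperature have the same local statistics. It follows that incongruent states exist only if periodic boundary conditions already see them.
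\end{abstract}

\tableofcontents

\section{Introduction}

The theory of spin glasses began with the model of Edwards and Anderson \cite{EA} (EA for short): Ising spins on $\Z^d$ with independent Gaussian nearest neighbor couplings. Bolthausen and Kistler \cite{BK} name it as the most natural model of the subject and set it aside as out of reach. They turn instead to the nonhierarchical GREM, whose energy is also a sum of independent Gaussian terms attached to overlapping groups of spins, and determine its limiting Gibbs measure. The mean field questions behind their work have since been largely answered. Panchenko \cite{Pa} derived ultrametricity from the Ghirlanda--Guerra identities. Aronow and Lopatto \cite{AL2} identified the overlap structure of the unperturbed Sherrington--Kirkpatrick model. The free energy of general nonconvex models was shown to converge by Ho \cite{Ho}, and was identified by Chen, Ho and Issa \cite{CHI}.

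For the EA model even the first step of such a program, the existence of a limit, has been missing. The correlation inequalities which serve for ferromagnets are not available, and the finite volume Gibbs measures may depend chaotically on the volume \cite{NS92}. Aizenman and Wehr \cite{AW} and Newman and Stein \cite{NS97} therefore consider the joint law of the couplings and the state, and extract a subsequence by compactness. The result is called a {\it metastate}. This leaves three questions, for which we refer to the review \cite{NS03}. Does the limit depend on the subsequence? Does it depend on the boundary condition? And can boundary conditions adapted to the couplings produce macroscopically different states, which remain invisible to, say, periodic ones?

To our knowledge, only partial answers were available. Newman and Stein \cite{NS98} showed that gauge related boundary conditions, such as periodic and antiperiodic ones, give the same metastates. Newman, Read and Stein \cite{NRS} proved at positive temperature that the pure states {\it within one} Gibbs state drawn from a metastate cannot be told apart by macroscopic observables. For results on ground states in two dimensions see \cite{NS01,ADNS}.

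We show that at zero temperature the answer to all three questions is no, in every dimension. (Boundary conditions which are not translation invariant are averaged over translations, as usual.) At positive temperature we prove the same for the barycenter of the metastate, and hence for the law of a typical pure state. All of this follows from one estimate: in a cube of side $L$, the local statistics of couplings and spins lie within $O(L^{-1/2})$ of a deterministic limit, simultaneously for all boundary conditions, with constants independent of the temperature.

We do not decide whether the EA model has many states, and we do not prove that it is ultrametric. At positive temperature and in the presence of many states, we also do not prove uniqueness of the metastate itself. We only show that it is determined by the law of the overlap fields.

The proof is short, and its ingredients have a history. The gauge transformation is classical, see Nishimori \cite{Ni}. The fact that Gaussian disorder, conditioned on a Gibbs sample, is strongly log-concave is not ours. It underlies recent work on mean field models, beginning as far as we know with Aronow and Lopatto \cite{AL1} and continued in \cite{BM,Ho,CHI}. That Gaussian concentration excludes the coexistence of equilibrium states is known for systems without disorder, see Chazottes and Redig \cite{CR}. Our contribution is to bring these together on the lattice. After a gauge transformation all boundary conditions lead to {\it the same} log-concave measure, and its concentration is strong enough to control all of them at once, even at zero temperature.

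\section{Lattice spin glasses and uniqueness}

Fix $d\ge2$. Let $\cP$ be a nonempty, translation invariant family of nonempty subsets of $\Z^d$ of diameter at most $r$ in the maximum norm. Let $(a_A,A\in\cP)$ be positive, translation invariant weights, and let $g=(g_A,A\in\cP)$ be independent standard Gaussians, with probability and expectation $\PP$ and $\E$. For $\s\in\{\pm1\}^{\Z^d}$ put $\s_A\defi\prod_{x\in A}\s_x$. The hamiltonian in a finite set $\La$ is
\begin{equation}\label{ham}
X_\La(\s)\defi\sum_{A\in\cP_\La}a_Ag_A\s_A,\qquad \cP_\La\defi\{A\in\cP:A\cap\La\ne\emptyset\}.
\end{equation}
The EA model is the case where $\cP$ is the set of nearest neighbor edges and $a_A=1$.

For $0\le\be<\infty$ and a boundary condition $\eta$, let $\G^\eta_\La$ be the probability proportional to $\exp[\be X_\La]$ on the configurations equal to $\eta$ outside $\La$. For $\be=\infty$, let it be the point mass at the maximizer.

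Almost surely this maximizer is unique for all $\La$ and $\eta$. Indeed, suppose that $\s,\s'$ differ on a finite nonempty set $D$. Translate some $A\in\cP$ so that its lexicographically smallest point is the largest point of $D$. Then $\s_A\ne\s'_A$, so $X_\La(\s)-X_\La(\s')$ is a nondegenerate Gaussian.

A {\it Gibbs state} for $g$ is a probability $\mu$ with $\mu=\int\G^\eta_\La\,\mu(d\eta)$ for all finite $\La$. For $\be=\infty$ this says that $\mu$ is carried by {\it ground states}, the configurations which no finite change improves. Translations act by $(\theta_x\s)_z=\s_{x+z}$ and $(\theta_xg)_A=g_{A+x}$. A {\it covariant Gibbs state} is a measurable map $g\mapsto\rho_g$ such that almost surely $\rho_g$ is a Gibbs state for $g$ and $\rho_{\theta_xg}=\theta_x\rho_g$. Equivalently, the joint law $\PP(dg)\rho_g(d\s)$ is translation invariant and conditionally Gibbs. We identify maps which agree almost surely.

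Let $\La_L\defi[-L/2,L/2)^d\cap\Z^d$. For $L>2r$, the {\it periodic} model on $\Z^d/L\Z^d$ uses those $g_A$ for which the smallest point of $A$ lies in $\La_L$. Its Gibbs average is written $\langle\cdot\rangle_L$; for $\be=\infty$ this is the uniform measure on the maximizers. Extending couplings and spins periodically gives a translation invariant joint law $P_{\be,L}$.

\begin{teor}[Uniqueness]\label{uniq}
For every $\be\in[0,\infty]$ there is exactly one covariant Gibbs state $\rho$. Its joint law $P_\be$ is ergodic, and $P_{\be,L}\to P_\be$ weakly as $L\to\infty$.
\end{teor}

By a {\it covariant metastate} we mean a translation covariant map $g\mapsto\kappa_g$, where $\kappa_g$ is a probability on the Gibbs states for $g$. This includes those of \cite{AW,NS97}. Its barycenter $\int\mu\,\kappa_g(d\mu)$ is a covariant Gibbs state. A probability on pairs $\{\s,-\s\}$ is determined by its barycenter, so Theorem \ref{uniq} gives at once:

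\begin{cor}\label{meta}
In the EA model, all covariant metastates at a given temperature have the same barycenter. At zero temperature there is exactly one covariant metastate carried by ground state pairs, and the joint law of the couplings and the periodic ground state pair converges to it along the full sequence.
\end{cor}

Some examples show the scope of the Theorem.
\begin{itemize}
\item[M1.] Adding the singletons to the edges gives the EA model in a centered Gaussian field.
\item[M2.] Attach to every translate $A$ of finitely many sets, and to every spin pattern on $A$, an independent Gaussian energy. This is the hamiltonian of \cite{BK}, placed on the lattice. Expanding in Walsh functions brings it to the form \eqref{ham}, up to a constant.
\item[M3.] If $\cP$ consists of the pairs $\{x,x+2e_i\}$, the system splits into independent copies of the EA model. The Theorem applies. But a product of nontrivial systems is not ultrametric \cite{BK}, so ultrametricity will require an argument which uses connectedness.
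\item[M4.] The random field Ising ferromagnet in $d\ge3$ has two covariant states at low temperature and weak disorder \cite{BrK}. It is thus essential that all interactions in \eqref{ham} are centered.
\end{itemize}

\section{The picture for all Gibbs states}

\subsection{Empirical averages and Main Theorem}

A {\it test function} is a bounded function $f(g,\s)$ which depends on finitely many couplings and spins and is Lipschitz in the couplings. For a cube $\La$ we set
\[
f_\La\defi\frac1{|\La|}\sum_xf\circ\theta_x ,
\]
where the sum runs over those $x\in\La$ for which $f\circ\theta_x$ involves only spins in $\La$ and couplings $g_A$ with $A\subset\La$. We use the same terms for functions $f(g,\s^1,\dots,\s^n)$ of $n$ replicas. We also write $\Av_L$ for the plain average over $x\in\La_L$.

\begin{teor}[Main Theorem]\label{main}
For every test function $f$ there is a constant $C$, which does not depend on $\be\in[0,\infty]$, with the following properties.
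\begin{itemize}
\item[a)] For every cube $\La$ of side $L$ and every $t\ge CL^{-1/2}$,
\[
\E\max_\eta\G^\eta_\La\big(|f_\La-P_\be f|>t\big)\le2\exp\big[-t^2L^d/C\big].
\]
\item[b)] Fix $\be$. For almost every $g$, for every Gibbs state $\mu$ for $g$, and for $\mu$-almost every $\s$,
\[
|f_{\La_L}(g,\s)-P_\be f|\le CL^{-1/2}\quad\text{for all large }L.
\]
For $\be=\infty$ this holds for every ground state.
\item[c)] $|P_{\be,L}f-P_\be f|\le CL^{-1/2}$.
\item[d)] $|P_\be f-P_{\be'}f|\le C|\be-\be'|$ for finite $\be,\be'$, and $P_\be f\to P_\infty f$ as $\be\to\infty$.
\end{itemize}
\end{teor}

The maximum in a) is inside the expectation: the boundary condition may be chosen after seeing the couplings. Part b) extends the single replica equivalence of \cite{NRS} to {\it all} Gibbs states. Part d) excludes first order transitions in the temperature.

Much as in \cite{BK}, the structure is already present among the configurations of nearly optimal energy. Call $\s$ {\it $\delta$-relevant} in $\La$ if no change inside $\La$ increases $X_\La(\s)$ by more than $\delta|\La|$.

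\begin{prop}\label{relevant}
For every test function $f$, almost surely,
\[
\lim_{\delta\downarrow0}\ \limsup_{L\to\infty}\ \max\big\{|f_{\La_L}(g,\s)-P_\infty f|:\ \s\ \text{is $\delta$-relevant in }\La_L\big\}=0 .
\]
\end{prop}

\subsection{Pure states and overlaps}

Let $\mathcal T$ be the tail $\s$-field of the spins. The {\it pure state} of $\s$ is $\mu^{g,\s}\defi\rho_g(\cdot\,|\mathcal T)(\s)$, see \cite[Chapter 7]{Ge}. For $\be=\infty$ it is $\delta_\s$. For a finite set $B\subset\Z^d$ define
\[
m_B(g)\defi\rho_g(\s_B),\qquad q_0(B)\defi\E\,m_B^2,\qquad q_1(B)\defi P_\be\big[\mu^{g,\s}(\s_B)^2\big].
\]
By Theorem \ref{uniq}, these quantities depend only on the model and on $\be$.

\begin{teor}\label{root}
For almost every $g$ and every Gibbs state $\mu$ for $g$,
\begin{align}
\lim_{L}\Av_L\ \mu(\s_{B+x})\,m_{B+x}&=q_0(B),\label{r1}\\
\limsup_{L}\Av_L\big(\mu(\s_{B+x})-m_{B+x}\big)^2&\le q_1(B)-q_0(B).\label{r2}
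\end{align}
For $\mu=\mu^{g,\s}$ and $P_\be$-almost every $(g,\s)$, the average in \eqref{r2} converges to the right hand side.
\end{teor}

Thus all states have the same overlap with $\rho_g$, which plays the role of the root in Parisi's tree. In the EA model, uniqueness implies that $\rho_g$ is symmetric under the spin flip $\mu\mapsto\bar\mu$, so $m_{\{0\}}=0$. The Edwards--Anderson order parameter $q_1(\{0\})$ is therefore the largest self-overlap of any Gibbs state, and typical pure states attain it.

For the EA model write $q_0,q_1$ for the values at an edge. By uniqueness they do not depend on its direction. Following \cite{HF}, call $\mu,\mu'$ {\it incongruent} if
\[
\limsup_L\Av_L\big(\mu(\s_{e+x})-\mu'(\s_{e+x})\big)^2>0
\]
for some edge $e$. For two ground states this means that they disagree on a set of edges of positive upper density.

\begin{teor}[No invisible states]\label{dich}
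In the EA model, for each $\be\in(0,\infty]$ exactly one of the following holds.
\begin{itemize}
\item[I.] $q_0=q_1$. Almost surely $\rho_g=\frac12(\mu+\bar\mu)$ for a pure state $\mu$, and no two Gibbs states whatsoever are incongruent. The periodic Gibbs measures converge to $\rho_g$ in probability.
\item[II.] $q_0<q_1$. For almost every $g$, two pure states drawn independently from $\rho_g$ are incongruent with positive probability. If $\be=\infty$, the periodic ground state pairs do not converge in probability.
\end{itemize}
\end{teor}

In particular, periodic ground states converge in probability if and only if there are no incongruent ground states at all.

Finally, an {\it invariant state of $n$ replicas} is a translation invariant law of $(g,\s^1,\dots,\s^n)$ with the following two properties. The couplings have law $\PP$. Given $g$ and all spins outside a finite set $\La$, the replicas have law $\bigotimes_l\G^{\s^l}_\La$. Independent samples from a state drawn from a covariant metastate are an example. The {\it overlap fields} are $\tau^l_x\defi\s^1_x\s^l_x$, and we write $\tau=(\tau^1,\dots,\tau^n)$, with $\tau^1\equiv1$.

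\begin{teor}\label{fields}
For every $\be\in[0,\infty]$ and every $n$, an invariant state of $n$ replicas is determined by the law of its overlap fields.
\end{teor}

\subsection{Outline of the proof of the Main Theorem}

We look at the couplings from the sampled configuration, that is, we replace $g_A$ by $y_A=g_A\s_A$. For a fixed boundary condition, $\s$ and $y$ turn out to be independent. The spins are uniform, and the law of $y$ is strongly log-concave and does not depend on the boundary condition (Section \ref{s:gauge}).

A macroscopic deviation of $f_\La$ therefore costs $\exp[-const\times L^d]$, while there are only $\exp[const\times L^{d-1}]$ boundary conditions. So no boundary condition produces such a deviation (Section \ref{s:supp}).

A large system imposes {\it some} boundary condition on each small cube inside it. The estimate thus passes from small to large scales and yields convergence (Section \ref{s:prop}). We work with $n$ replicas, since this costs nothing.

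\medskip\noindent{\bf Constants.} $C$ may change from line to line. It depends on $f$, $n$ and the model, but never on $\be$, the cube or the boundary conditions.

\section{The couplings seen from a configuration}

\subsection{Gauge transformation and concentration}\label{s:gauge}

We use the following standard consequence of the Pr\'ekopa--Leindler inequality, see \cite{BL}. Let $\gamma$ be the standard Gaussian measure on $\R^k$. Let $\nu$ be a probability whose density with respect to $\gamma$ is log-concave; the density may vanish outside a convex set. Then every $K$-Lipschitz function $F$ satisfies
\begin{equation}\label{conc}
\int\exp\big[F-\nu F\big]\,d\nu\le\exp\big[K^2/2\big],\qquad \Var_\nu F\le K^2 .
\end{equation}

Fix a cube $\La$ of side $L$, and let $\overline\La$ be the union of $\La$ and the sets in $\cP_\La$. Then
\[
|\cP_\La|\le CL^d,\qquad |\overline\La\setminus\La|\le CL^{d-1}.
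\]
Only the spins in $\overline\La$ matter, and we restrict all configurations to this set. For $\omega\in\{\pm1\}^{\overline\La}$, $y\in\R^{\cP_\La}$ and $\be<\infty$, put
\[
w(\omega,y)\defi\Big(\sum_{\omega'}\exp\Big[\be\sum_{A\in\cP_\La}a_Ay_A(\omega'_A-\omega_A)\Big]\Big)^{-1},
\]
where $\omega'$ runs over the configurations equal to $\omega$ outside $\La$. For $\be=\infty$, let $w(\omega,\cdot)$ be the indicator of the convex cone on which all the inner sums are nonpositive. In both cases $w(\omega,\cdot)$ is log-concave, because a sum of exponentials of linear forms is log-convex.

Almost surely $\G^\eta_\La(\s)=w(\s,g)$ whenever $\s=\eta$ outside $\La$. Substituting $\s\omega'$ for $\omega'$ in the definition gives
\begin{equation}\label{gauge}
w(\s\omega,g)=w(\omega,g\s),\qquad (g\s)_A\defi g_A\s_A .
\end{equation}

\begin{lem}\label{planted}
Fix boundary conditions $\eta^1,\dots,\eta^n$. Sample $g$, and then $(\s^1,\dots,\s^n)$ from $\bigotimes_l\G^{\eta^l}_\La$. Let $s$ be the restriction of $\s^1$ to $\La$, and let $y=g\s^1$. Conditionally on the overlap fields $\tau$ on $\overline\La$, the variables $s$ and $y$ are independent, $s$ is uniform on $\{\pm1\}^\La$, and $y$ has the law
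\[
\nu_\tau(dy)\ \propto\ \prod_{l=1}^nw(\tau^l,y)\,\gamma(dy).
\]
\end{lem}

\begin{proof}
The overlap fields outside $\La$ are prescribed by the boundary conditions. The replicas are in bijection with the pairs $(s,\tau)$ for which $\tau$ has these prescribed values. For fixed $s$, the map $g\mapsto y$ changes some signs, and so preserves $\gamma$. By \eqref{gauge}, $w(\s^l,g)=w(\tau^l,y)$. Hence the joint law of $(s,\tau,y)$ is $\prod_lw(\tau^l,y)\gamma(dy)$. This expression does not involve $s$.
\end{proof}

For $n=1$ there is nothing to condition on, and the law of $(s,y)$ is the same for all $\eta$.

Let $f$ be a test function of $n$ replicas. For $A\subset\La$ we have $g_A=y_As_A$, and on $\La$ we have $\s^l=s\tau^l$. So $f_\La$ is a function of $(s,\tau,y)$ which does not involve the boundary conditions. Let $M_\La(\tau)$ be its mean when $s$ is uniform and $y$ is independent of $s$ with law $\nu_\tau$. If $\prod_lw(\tau^l,\cdot)$ vanishes almost everywhere, then $\tau$ almost surely does not occur, and we put $M_\La(\tau)=0$.

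\begin{lem}\label{subg}
In the setting of Lemma \ref{planted}, for all $\lambda\in\R$,
\[
\E\Big(\bigotimes_l\G^{\eta^l}_\La\Big)\Big(\exp\big[\lambda\big(f_\La-M_\La(\tau)\big)\big]\Big)\le\exp\big[C\lambda^2L^{-d}\big].
\]
\end{lem}

\begin{proof}
Condition on $\tau$. Each coupling enters a bounded number of terms of $f_\La$. For fixed $s$ we therefore have
\[
|f_\La(s,y)-f_\La(s,y')|\le CL^{-d}\sum_A|y_A-y'_A|\le CL^{-d/2}\|y-y'\|_2 .
\]
The density of $\nu_\tau$ is log-concave, so \eqref{conc} controls the deviation of $f_\La$ from $h(s)\defi\int f_\La(s,y)\,\nu_\tau(dy)$.

For fixed $y$, flipping $s_x$ changes only the spins at $x$ and the signs of the $g_A$ with $x\in A$. This affects a bounded number of terms, and $f$ is bounded. So $h$ changes by at most $CL^{-d}$. The bounded differences inequality for the $L^d$ independent signs $s_x$ gives
\[
E\exp\big[\lambda(h(s)-M_\La(\tau))\big]\le\exp\big[C\lambda^2L^{-d}\big].
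\]
Multiplying the two bounds proves the claim.
\end{proof}

\subsection{Suppression of the boundary condition}\label{s:supp}

\begin{prop}\label{supp}
For all $t>0$,
\begin{equation}\label{tail}
\E\max_{\eta^1,\dots,\eta^n}\Big(\bigotimes_l\G^{\eta^l}_\La\Big)\big(|f_\La-M_\La(\tau)|>t\big)\le2\exp\big[CL^{d-1}-t^2L^d/C\big],
\end{equation}
and
\begin{equation}\label{mean}
\E\max_{\eta^1,\dots,\eta^n}\Big(\bigotimes_l\G^{\eta^l}_\La\Big)\big(|f_\La-M_\La(\tau)|\big)\le CL^{-1/2}.
\end{equation}
\end{prop}

\begin{proof}
For fixed boundary conditions, Lemma \ref{subg} and Markov's inequality bound the averaged probability by $2\exp[-t^2L^d/C]$. There are $2^{n|\overline\La\setminus\La|}\le\exp[CL^{d-1}]$ choices of boundary conditions. Bounding the maximum by the sum gives \eqref{tail}.

The left hand side of \eqref{mean} is at most the integral over $t>0$ of the left hand side of \eqref{tail}. The latter is always at most $1$. For $t\ge2CL^{-1/2}$, with the constant of \eqref{tail}, it is at most $2\exp[-t^2L^d/2C]$. This proves \eqref{mean}.
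\end{proof}

We use \eqref{mean} in the following form. Let $Q$ be any law of couplings and $n$ replicas under which $(g_A,A\in\cP_\La)$ are independent standard Gaussians. Assume that, given the couplings and the spins outside $\La$, the replicas have law $\bigotimes_l\G^{\s^l}_\La$. Then
\begin{equation}\label{any}
Q\big|f_\La-M_\La(\tau)\big|\le CL^{-1/2}.
\end{equation}

\subsection{Propagation to larger scales}\label{s:prop}

Now let $n=1$. Then $M_\La$ is a number $M_L$, which depends on the cube only through its side, and $M_L=\E\,\G^\eta_\La(f_\La)$ for every $\eta$.

\begin{prop}\label{limit}
The limit $M(f)\defi\lim_LM_L$ exists, and $|M_L-M(f)|\le CL^{-1/2}$.
\end{prop}

\begin{proof}
Let $\ell<L$. Choose disjoint cubes $\La^1,\dots,\La^k\subset\La$ of side $\ell$ which cover all but $C\ell L^{d-1}$ sites. Then
\[
\Big|f_\La-\frac1k\sum_{i}f_{\La^i}\Big|\le C\Big(\frac1\ell+\frac\ell L\Big).
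\]
The law $\PP(dg)\G^\eta_\La(d\s)$ satisfies the hypothesis of \eqref{any} in each $\La^i$. Therefore
\[
|M_L-M_\ell|\le C\ell^{-1/2}+C\ell/L .
\]
Letting $L\to\infty$ shows that $\limsup M_L$ and $\liminf M_L$ are both within $C\ell^{-1/2}$ of $M_\ell$, for every $\ell$.
\end{proof}

\section{The Gibbs measure}

\noindent{\bf Proof of Theorem \ref{uniq}.}
The laws $P_{\be,L}$ are tight. Every limit point is translation invariant and has marginal $\PP$. It is also conditionally Gibbs. For finite $\be$ this is because $\G^\eta_\La$ is continuous in $(g,\eta)$. For $\be=\infty$ it is because the pairs $(g,\s)$ in which $\s$ is a ground state form a closed set. So a covariant Gibbs state exists.

Let $P$ be the joint law of any covariant Gibbs state. By translation invariance, $|Pf-Pf_{\La_L}|\le C/L$. By \eqref{any} and Proposition \ref{limit},
\begin{equation}\label{l1}
P\big|f_{\La_L}-M(f)\big|\le CL^{-1/2}.
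\end{equation}
Hence $Pf=M(f)$ for every test function, and this determines $P$. Convergence of $P_{\be,L}$ follows from tightness and uniqueness. By \eqref{l1}, the ergodic averages of all test functions converge to constants, so $P$ is ergodic. \hfill$\square$

\medskip\noindent{\bf Proof of Theorem \ref{main}.}
We now know that $M(f)=P_\be f$.

a) Suppose that $t$ is at least a large constant times $L^{-1/2}$. By Proposition \ref{limit}, $|f_\La-P_\be f|>t$ implies $|f_\La-M_L|>t/2$. In \eqref{tail}, applied with $t/2$, the surface term is then at most half of the volume term. The claim follows.

b) Take $t=CL^{-1/2}$ in a). The bounds are summable in $L$, because $d\ge2$. So for almost every $g$,
\[
\sum_L\max_\eta\G^\eta_{\La_L}\big(|f_{\La_L}-P_\be f|>CL^{-1/2}\big)<\infty .
\]
Fix such a $g$. Every Gibbs state $\mu$ is a mixture of the $\G^\eta_{\La_L}$, so the Borel--Cantelli lemma applies under $\mu$. For $\be=\infty$, the point mass at any ground state is a Gibbs state.

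c) The law $P_{\be,L}$ satisfies the hypothesis of \eqref{any} in a cube of side $L-2r$, and it is translation invariant. Conclude with Proposition \ref{limit}.

d) Fix $\eta$ and $\be<\infty$. Under $\PP(dg)\G^\eta_\La(d\s)$, the variance of $f_\La$ is at most $CL^{-d}$ by Lemma \ref{subg}. Since $X_\La(\s)=\sum_Aa_Ay_A$, Lemma \ref{planted} and \eqref{conc} give
\begin{equation}\label{energy}
\Var X_\La(\s)\le\sum_{A\in\cP_\La}a_A^2\le CL^d .
\end{equation}
The expected variance under $\G^\eta_\La$ is at most the total variance. By the Cauchy--Schwarz inequality,
\[
\Big|\frac{d}{d\be}M_L\Big|=\big|\E\Cov_{\G^\eta_\La}(f_\La,X_\La)\big|\le C ,
\]
and we let $L\to\infty$. Finally, each $M_L$ is continuous at $\be=\infty$, because the maximizer is almost surely unique. The convergence in Proposition \ref{limit} is uniform in $\be$, so the limit is continuous there too. \hfill$\square$

\medskip\noindent{\bf Proof of Theorem \ref{fields}.}
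Let $P$ be an invariant state of $n$ replicas. By \eqref{any} and translation invariance, $Pf=\lim_LP\big[M_{\La_L}(\tau)\big]$ for every test function. The right hand side depends only on the law of $\tau$. \hfill$\square$

\medskip\noindent{\bf Proof of Proposition \ref{relevant}.}
Let $\be=\infty$. Arrange cubes $\La^i$ of side $\ell$ periodically in $\Z^d$, separated by corridors of width $r$, so that no $A\in\cP$ meets two of them. Let $\Delta_i>0$ be the minimum, over boundary conditions, of the gap between the two largest values of $X_{\La^i}$. Put
\[
D_i\defi\max_\eta\G^\eta_{\La^i}\big(|f_{\La^i}-P_\infty f|\big).
\]
The pairs $(\Delta_i,D_i)$ are i.i.d. By \eqref{mean} and Proposition \ref{limit}, $\E D_i\le C\ell^{-1/2}$.

Let $\s$ be $\delta$-relevant in $\La_L$. Consider the cubes $\La^i\subset\La_L$ in which $\s$ is not the maximizer for its own boundary condition. We may optimize in all of them simultaneously, so their gaps sum to at most $\delta L^d$. For any $u>0$, at most $\delta L^d/u$ of them have $\Delta_i>u$. In each cube where $\s$ is the maximizer, $|f_{\La^i}-P_\infty f|\le D_i$. By the law of large numbers, the upper limit in the statement is almost surely at most
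\[
C\big(\ell^{-1/2}+\PP[\Delta_1\le u]+\delta\ell^d/u\big).
\]
Let $\delta\downarrow0$, then $u\downarrow0$, and then $\ell\to\infty$. \hfill$\square$

\section{Proof of Theorems \ref{root} and \ref{dich}}

We first remove the regularity assumption on the dependence on the couplings.

\begin{lem}\label{meas}
Let $f(g,\s)$ be bounded and measurable, and let it depend on finitely many spins. Then $\E\langle f(g,\cdot)\rangle_L\to P_\be f$. Moreover, for almost every $g$ and every Gibbs state $\mu$ for $g$, we have $\Av_L\,\mu(f\circ\theta_x)\to P_\be f$.
\end{lem}

\begin{proof}
Given $\epsilon>0$, choose a test function $f'$ such that $D(g)\defi\max_\s|f(g,\s)-f'(g,\s)|$ satisfies $\E D\le\epsilon$. For $f'$, the two claims follow from Theorem \ref{main} c) and b), together with bounded convergence. In the first claim, replacing $f'$ by $f$ costs at most $\E D$. In the second it costs at most $\Av_LD(\theta_xg)$. This does not depend on $\mu$, and it converges almost surely to $\E D$ by the ergodic theorem.
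\end{proof}

For $B\subset\La_k$ set $\phi^B_k(g,\s)\defi\G^\s_{\La_k}(\s_B)$. This is the conditional expectation of $\s_B$ under $\rho_g$, given the spins outside $\La_k$. By backward martingale convergence,
\begin{equation}\label{back}
\phi^B_k\ \longrightarrow\ \phi^B\defi\mu^{g,\s}(\s_B)\qquad P_\be\text{-almost surely and in }L^2 .
\end{equation}
Since $\rho_g(\phi^B)=m_B$, we have $P_\be\big[(\phi^B-m_B)^2\big]=q_1(B)-q_0(B)$.

\medskip\noindent{\bf Proof of Theorem \ref{root}.}
Lemma \ref{meas} with $f=\s_B\,m_B(g)$ gives \eqref{r1}.

For every Gibbs state, $\mu(\s_{B+x})=\mu(\phi^B_k\circ\theta_x)$. By Jensen's inequality and Lemma \ref{meas},
\[
\limsup_L\Av_L\big(\mu(\s_{B+x})-m_{B+x}\big)^2\le P_\be\big[(\phi^B_k-m_B)^2\big].
\]
Letting $k\to\infty$ and using \eqref{back} gives \eqref{r2}. The last assertion is the ergodic theorem for the function $(\phi^B-m_B)^2$ under $P_\be$. \hfill$\square$

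\medskip\noindent{\bf Proof of Theorem \ref{dich}.}
{\it Case I.} The absence of incongruent states is immediate from \eqref{r2}. We know that $\phi^e=m_e$ almost surely for every edge $e$, and we claim that
\begin{equation}\label{even}
\phi^B=m_B\quad P_\be\text{-almost surely, for every $B$ of even cardinality.}
\end{equation}
Every such $\s_B$ is a product of edge variables. For $\be=\infty$ we have $\phi^B=\s_B$, and the claim is clear.

For finite $\be$ we modify finitely many couplings, a device familiar from \cite{AW,NS97}. Let $E$ be a finite set of edges and let $u\in\R^E$. Replacing $g$ by $g+u$ changes each periodic Gibbs probability by a factor of at most $\exp[2\be\|u\|_1]$. Let $\Phi\ge0$ be a continuous, compactly supported function of finitely many spins and finitely many couplings, including those in $E$. Shifting the Gaussian variables and letting $L\to\infty$, we obtain
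\[
P_\be\big[\Phi(g+u,\s)\big]\le e^{2\be\|u\|_1}P_\be\Big[\Phi(g,\s)\,e^{u\cdot g-\|u\|_2^2/2}\Big].
\]
So the law of $(g+u,\s)$ under $P_\be$ is absolutely continuous with respect to $P_\be$. It follows that almost surely $\phi^e_k(g+u,\s)\to m_e(g+u)$.

On the other hand, put $Y_u\defi\exp\big[\be\sum_{e\in E}u_e\s_e\big]$. For $e\in E$ and large $k$,
\[
\phi^e_k(g+u,\s)=\frac{\G^\s_{\La_k}(\s_eY_u)}{\G^\s_{\La_k}(Y_u)}\ \longrightarrow\ \frac1\be\,\frac{\partial}{\partial u_e}\log\mu^{g,\s}(Y_u),
\]
by \eqref{back}. Thus, almost surely, the gradient of $u\mapsto\log\mu^{g,\s}(Y_u)$ at all rational points is a function of $g$ alone. This function of $u$ is smooth and vanishes at $0$, so it is itself determined by $g$. Since Laplace transforms determine laws, the law of $(\s_e,e\in E)$ under $\mu^{g,\s}$ depends only on $g$. It therefore coincides with the law under $\rho_g$, which proves \eqref{even}.

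The state $\rho_g$ is symmetric, so \eqref{even} says that $\rho_g=\frac12(\mu^{g,\s}+\bar\mu^{g,\s})$. For even $B$ and $L$ large, $\langle\s_B\rangle_L=\langle\phi^B_k\rangle_L$. By Lemma \ref{meas},
\[
\limsup_L\E\big|\langle\s_B\rangle_L-m_B\big|\le P_\be\big|\phi^B_k-m_B\big| .
\]
The right hand side tends to $0$ as $k\to\infty$, by \eqref{back} and \eqref{even}. For odd $B$, both $\langle\s_B\rangle_L$ and $m_B$ vanish. Hence the periodic measures converge to $\rho_g$ in probability.

\smallskip
{\it Case II.} Let $\s,\s'$ be independent samples from $\rho_g$. By the ergodic theorem for the couplings, for almost every $g$,
\[
\rho_g^{\otimes2}\Big[\Av_L\big(\phi^{e+x}(g,\s)-\phi^{e+x}(g,\s')\big)^2\Big]\ \longrightarrow\ 2(q_1-q_0)>0 .
\]
The averages are bounded. By Fatou's lemma, their upper limit is positive with positive $\rho_g^{\otimes2}$-probability.

Finally, let $\be=\infty$, and suppose that $\langle\s_e\rangle_L\in\{\pm1\}$ converges in probability to some $v(g)$. Lemma \ref{meas} then gives $P_\infty[\s_e\,v(g)]=1$. Hence $m_e=v$ and $q_0=1=q_1$, a contradiction. \hfill$\square$

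\begin{rem}
In the periodic EA model, let $N=dL^d$ be the number of edges, and let $Q_{ll'}=N^{-1}\sum_e\s^l_e\s^{l'}_e$ be the link overlap. Lemma \ref{planted} for $n=1$ holds on the torus with the same proof. So, as in \eqref{energy}, the energy has total variance at most $N$. For $0<\be<\infty$ and a function $\Phi$ of $n$ replicas with $|\Phi|\le1$, Gaussian integration by parts then gives
\[
\Big|\,n\,\E\langle\Phi\,Q_{1,n+1}\rangle_L-\E\langle\Phi\rangle_L\,\E\langle Q_{12}\rangle_L-\sum_{l=2}^n\E\langle\Phi\,Q_{1l}\rangle_L\Big|\le\frac1{\be\sqrt N}.
\]
The linear Ghirlanda--Guerra identities, proved in \cite{CG} on average over $\be$, therefore hold at every temperature. Model M3 satisfies the same identities. Whether case II of Theorem \ref{dich} occurs, and whether it is then ultrametric, remains open.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AW} M. Aizenman and J. Wehr, Rounding effects of quenched randomness on first-order phase transitions, Comm. Math. Phys. 130 (1990), 489--528.

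\bibitem{ADNS} L.-P. Arguin, M. Damron, C. M. Newman and D. L. Stein, Uniqueness of ground states for short-range spin glasses in the half-plane, Comm. Math. Phys. 300 (2010), 641--657.

\bibitem{AL1} P. M. Aronow and P. Lopatto, Quantitative Parisi formulas and fluctuations in the Sherrington--Kirkpatrick model, arXiv:2609.09103.

\bibitem{AL2} P. M. Aronow and P. Lopatto, Overlap structure of mixed even $p$-spin models, arXiv:2609.17442.

\bibitem{BL} S. G. Bobkov and M. Ledoux, From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities, Geom. Funct. Anal. 10 (2000), 1028--1052.

\bibitem{BK} E. Bolthausen and N. Kistler, On a nonhierarchical version of the generalized random energy model, II: Ultrametricity, Stochastic Process. Appl. 119 (2009), 2357--2386.

\bibitem{BM} J. Boursier and J.-C. Mourrat, Free energy of non-convex multi-species Ising spin glasses with external fields, arXiv:2610.18350.

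\bibitem{BrK} J. Bricmont and A. Kupiainen, Phase transition in the 3d random field Ising model, Comm. Math. Phys. 116 (1988), 539--572.

\bibitem{CR} J.-R. Chazottes and F. Redig, Relative entropy, Gaussian concentration and uniqueness of equilibrium states, Entropy 24 (2022), 1513.

\bibitem{CHI} H.-B. Chen, F.-H. Ho and V. Issa, Free energy of non-convex vector spin glasses, arXiv:2610.18744.

\bibitem{CG} P. Contucci and C. Giardin\`a, The Ghirlanda--Guerra identities, J. Stat. Phys. 126 (2007), 917--931.

\bibitem{EA} S. F. Edwards and P. W. Anderson, Theory of spin glasses, J. Phys. F 5 (1975), 965--974.

\bibitem{Ge} H.-O. Georgii, Gibbs Measures and Phase Transitions, de Gruyter, 1988.

\bibitem{Ho} F.-H. Ho, Convergence of the free energy of vector spin glasses with non-convex interactions, arXiv:2609.39307.

\bibitem{HF} D. A. Huse and D. S. Fisher, Pure states in spin glasses, J. Phys. A 20 (1987), L997--L1003.

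\bibitem{NRS} C. M. Newman, N. Read and D. L. Stein, Proof of single-replica equivalence in short-range spin glasses, Phys. Rev. Lett. 130 (2023), 077102.

\bibitem{NS92} C. M. Newman and D. L. Stein, Multiple states and thermodynamic limits in short-ranged Ising spin-glass models, Phys. Rev. B 46 (1992), 973--982.

\bibitem{NS97} C. M. Newman and D. L. Stein, Metastate approach to thermodynamic chaos, Phys. Rev. E 55 (1997), 5194--5211.

\bibitem{NS98} C. M. Newman and D. L. Stein, Simplicity of state and overlap structure in finite-volume realistic spin glasses, Phys. Rev. E 57 (1998), 1356--1366.

\bibitem{NS01} C. M. Newman and D. L. Stein, Are there incongruent ground states in 2D Edwards--Anderson spin glasses?, Comm. Math. Phys. 224 (2001), 205--218.

\bibitem{NS03} C. M. Newman and D. L. Stein, Ordering and broken symmetry in short-ranged spin glasses, J. Phys.: Condens. Matter 15 (2003), R1319--R1364.

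\bibitem{Ni} H. Nishimori, Internal energy, specific heat and correlation function of the bond-random Ising model, Progr. Theoret. Phys. 66 (1981), 1169--1181.

\bibitem{Pa} D. Panchenko, The Parisi ultrametricity conjecture, Ann. of Math. 177 (2013), 383--393.

\end{thebibliography}

\end{document}
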